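\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\br}[1]{\langle#1\rangle}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\mm}{\mathfrak{m}}
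\newcommand{\nn}{\mathfrak{n}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\pau}{\mathsf{s}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Complex structures and linear groups of symmetric spaces]{Complex structures and the linear group of Banach spaces with a symmetric basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a symmetric basis forces neither the uniqueness of the complex structure of a Banach space nor the connectedness of its linear group. We construct a superreflexive space with a $1$-symmetric basis whose real version carries a continuum of pairwise non-isomorphic complex structures, none of them isomorphic to its conjugate. Over either field its linear group has a continuum of components, and over the complex field all the homotopy groups of this group are nontrivial. We graft onto the block averages of a symmetric space an algebra of matrices, much as the Dilworth--Kalton--Kutzarova method grafts a basis, and we use the Borsuk--Ulam theorem to prove that the topological invariants of those matrices survive.
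\end{abstract}

\maketitle

\section{Introduction}\noindent
Banach spaces with a symmetric basis are the closest relatives of $\ell_p$ and $c_0$, and they inherit a good deal of their structure. They are isomorphic to their squares and to their hyperplanes, and whenever such a space is split into two summands, one of them contains a complemented copy of the whole space (see \cite{CL}, and \cite{AK} for a recent account). Here we are concerned with two further features of the classical sequence spaces, and with the question whether symmetry alone accounts for them.

The first one is the uniqueness of the complex structure. Bourgain \cite{Bourgain} discovered that two complex Banach spaces can be isomorphic over the reals without being isomorphic over the complex field, and Kalton \cite{Kalton} gave an explicit example. Later, Anisca \cite{Anisca} found subspaces of $L_p$ with a continuum of complex structures, and Ferenczi \cite{Ferenczi} found spaces with any prescribed finite number of them. In the positive direction, an argument of Kalton recorded in \cite{FG} gives uniqueness for $\ell_p$, $c_0$, $L_p$ and $C[0,1]$. The problem whether uniqueness holds for all spaces with a symmetric, or subsymmetric, basis was investigated by Cuellar Carrera \cite{Cuellar}. We are not aware of an earlier counterexample even among spaces with an unconditional basis.

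The second one is the contractibility of the group $\GL(\XX)$ of invertible operators. It was proved for Hilbert spaces by Kuiper \cite{Kuiper}, and for $\ell_p$ and $c_0$ by Neubauer \cite{Neubauer}, whereas Douady \cite{Douady} showed that $\GL(\ell_2\oplus c_0)$ is disconnected. Mityagin \cite{Mityagin} turned the positive arguments into a general scheme. This scheme needs operators to stay bounded when they are repeated infinitely many times along a diagonal, which a symmetric basis does not guarantee. To our knowledge, it has remained undecided whether the linear group of a space with a symmetric basis must be contractible, or even connected.

In this paper we answer both questions in the negative with a single superreflexive symmetric sequence space. Its real version has a continuum of pairwise non-isomorphic complex structures, and none of them is isomorphic to its conjugate (Theorem~\ref{thm:complex}). Its linear group has a continuum of components over either field (Theorem~\ref{thm:GL}), and in the complex case no homotopy group of it vanishes (Corollary~\ref{cor:homotopy}).

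We use averaging projections, as does the method of Dilworth, Kalton and Kutzarova \cite{DKK} (DKK method for short), as extended by Albiac, Ansorena and Berasategui \cite{AAB}. There one splits a symmetric space by means of an averaging projection, leaves the mean-zero part alone, and grafts a foreign basis onto the block averages. The point of \cite{AAB} is that the graft may be very badly behaved, because long blocks absorb its defects, and that those defects can still be detected in the resulting space. We graft matrices indexed by large discrete tori. The defects to be detected are now the flow of a shift and the Chern number of a projection.

Several other ideas are borrowed. The space is built from a lacunary family of interpolation norms, as in \cite{Lindenstrauss,Szankowski,Davis}. These norms are assembled by a lattice which combines the varying exponents of Figiel \cite{Figiel} with the coding of Maurey and Rosenthal \cite{MR}. The use of coding to control all the operators on a space, and of $K$-theory to tell spaces apart, comes from Gowers and Maurey \cite{GM}. The flow and the Chern number of matrices concentrated near the diagonal are known invariants (see \cite{EL} and \cite[Appendix C]{Kitaev}), and the symbol in Section~\ref{sect:complex} is a lattice version of the one in \cite{RG}. The main obstacle is that a symmetric space has a great many operators, and that the decomposition of a vector into scales is not linear. We therefore replace the usual index computations with an argument about odd nonlinear maps, which occupies Section~\ref{sect:BU}.

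\section{Background and terminology}\noindent
Scalars are complex unless we say otherwise. A \emph{symmetric sequence space} is a Banach space $\XX$ of sequences whose unit vector system is a $1$-symmetric basis. Its real-valued elements form a real space $\XX^\RR$ with the same property. For $d\in\NN$ we denote by $\XX_d$ the space of sequences $x$ in the Euclidean space $\CC^d$ whose pointwise norm $\abs{x}$ belongs to $\XX$. Then $\XX_d\simeq\XX^d\simeq\XX$, and likewise over the reals. We write $\Ind_A$ for the indicator function of $A\subseteq\NN$, and $\BB(\XX)$ for the algebra of bounded operators on $\XX$.

A \emph{complex structure} on a real Banach space is an operator $J$ with $J^2=-\Id$. It defines a complex space in which $J$ is multiplication by $i$, and $-J$ defines the conjugate space. The spaces defined by $J$ and $J'$ are isomorphic if and only if $AJ=J'A$ for some invertible real operator $A$.

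Two idempotents $P$ and $Q$ are \emph{equivalent} if $P=ST$ and $Q=TS$ for some operators $S$ and $T$. Replacing $T$ with $QTP$ and $S$ with $PSQ$, we can then assume that $T=QTP$ and $S=PSQ$.

Besides Kahane's inequality, we will use the following standard facts.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F:concave} A Banach lattice with a lower $4$-estimate is $5$-concave \cite[Theorem 1.f.7]{LT}.
\item\label{F:type} A Banach lattice with nontrivial type is superreflexive \cite[\S1.f]{LT}.
\item\label{F:BU} (Borsuk--Ulam) A continuous odd map from a finite-dimensional real space into one of smaller dimension vanishes at some nonzero point.
\item\label{F:Bott} (Bott periodicity) If $\mathcal A$ is a unital complex Banach algebra, then $\varinjlim_d\pi_n(\GL_d(\mathcal A))$ is $K_1(\mathcal A)$ for $n$ even and $K_0(\mathcal A)$ for $n$ odd \cite[\S\S8--9]{Blackadar}.
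\end{enumerate}

A \emph{shape} is a pair $(\Lambda,R)\in\NN^2$. A \emph{level} of this shape is an interval $I\subseteq\NN$ with $\Lambda^2R$ elements, cut into $\Lambda^2$ consecutive intervals of length $R$, its \emph{cells}. We label the cells as $I_c$, $c\in\Gamma_\Lambda:=\{1,\dots,\Lambda\}^2$, going up and down the columns, so that the labels of consecutive cells differ by a unit vector of $\ZZ^2$. We identify $\Gamma_\Lambda$ with $(\ZZ/\Lambda\ZZ)^2$, write $\abs{c-c'}$ for the graph distance in this torus, and put $\br{c}=1+\abs{c}$. Note that
\begin{equation}\label{eq:sum}
\sup_\Lambda\sum_{c\in\Gamma_\Lambda}\br{c}^{-4}<\infty.
\end{equation}

\section{A symmetric space whose operators preserve scales}\noindent
We first build an auxiliary lattice. Fix a sequence $(\tau_k)_{k=1}^\infty$ in which every shape occurs infinitely often, and put $p_k=2-1/(k+1)$. Recursively, choose an integer $m_k\ge2$ with
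\begin{equation}\label{eq:mk}
(\abs{V_1}+\dots+\abs{V_{k-1}})\,m_k^{1/2-1/p_k}+m_k^{1/p_{k+1}-1/p_k}\le2^{-k},
\end{equation}
and let $V_k$ be the next interval of $\NN$ made of $k4^{k+1}m_k^4$ consecutive levels of shape $\tau_k$. Thus $\NN$ is partitioned into levels, and these are the only levels considered from now on.

Fix a one-to-one map $\kappa$ which assigns to each pair $(k,E)$ with $E\subseteq V_k$ an integer $\kappa(k,E)>k$ such that $\tau_{\kappa(k,E)}=\tau_k$. A \emph{chain} is a sequence of pairs $(k_s,E_s)$ with $E_s\subseteq V_{k_s}$ and $k_{s+1}=\kappa(k_s,E_s)$. A finite set is \emph{special} if it is contained in $\bigcup_sE_s$ for some chain. In particular, every subset of $V_k$ is special. For a scalar sequence $z$ and $F\subseteq\NN$ we set
\[
\abs{z}_F=\Big(\sum_k\norm{\Ind_{F\cap V_k}z}_{p_k}^2\Big)^{1/2},\qquad
\norm{z}_\GG=\sup\Big(\sum_{i=1}^n\abs{z}_{F_i}^4\Big)^{1/4},
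\]
the supremum being taken over all finite families of pairwise disjoint special sets. Let $\GG$ be the Banach lattice of all $z$ with $\norm z_\GG<\infty$.

\begin{lemma}\label{lem:G}
The lattice $\GG$ has the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*,widest=iii]
\item\label{G:1} $\abs z_F\le\norm z_\GG\le\abs z_\NN\le\norm z_1$ for every special set $F$. In particular, $\norm z_\GG=\norm z_{p_k}$ if $z$ is supported in $V_k$.
\item\label{G:2} $\GG$ is $5$-concave.
\item\label{G:3} The sublattice of vectors supported in $\bigcup_{i\ge k}V_i$ is $p_k$-convex with constant $1$.
\item\label{G:4} If $(k_s,E_s)_{s=1}^r$ is a chain and $z_s$ is supported in $V_{k_s}\setminus E_s$, then $\norm{\sum_sz_s}_\GG^4\le\sum_s\norm{z_s}_\GG^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $p_k\le2$, we have $\sum_i\abs z_{F_i}^2\le\abs z_\NN^2$ for disjoint sets $F_i$. This gives \ref{G:1}. Subsets of special sets are special, so $\GG$ satisfies a lower $4$-estimate, and \ref{G:2} follows from \ref{F:concave}. On the sublattice in \ref{G:3}, the norm is built from the moduli of the coordinates by taking suprema and $\ell_q$-sums with $q\ge p_k$, so it is $p_k$-convex.

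To prove \ref{G:4}, let $F$ be a special set which meets $V_{k_s}$ and $V_{k_{s'}}$, where $s<s'$. Both indices occur in a chain covering $F$. As $\kappa$ is one-to-one, that chain and the given one agree when read backwards from $k_{s'}$ down to $k_s$. Hence $F\cap V_{k_s}\subseteq E_s$. So each special set meets the support of at most one $z_s$, and for disjoint special sets $F_i$ we get
\[
\sum_i\Big|\sum_sz_s\Big|_{F_i}^4=\sum_s\sum_i\norm{\Ind_{F_i}z_s}_{p_{k_s}}^4\le\sum_s\norm{z_s}_{p_{k_s}}^4.\qedhere
\]
\end{proof}

If $j$ belongs to the level $I$, put $\omega_j=2\abs I$. Choose positive integers $t_1<t_2<\cdots$, each dividing the next, which grow so fast that the numbers
\[
\theta_{ij}=\min\Big\{\frac{t_i}{t_j},\frac{t_j}{t_i}\Big\},\qquad\gamma_j=\sum_{i\ne j}\omega_i\omega_j\theta_{ij}
\]
satisfy $\sum_j\gamma_j\le1$. For a sequence $x\in\ell_4$ with values in $\CC^d$, its \emph{size at the scale $j$} is
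\[
\rho_j(x)=\inf\{t_j^{-1}\norm f_2+t_j\norm g_4\colon x=f+g\}.
\]
This norm depends only on $\abs x$, and it is monotone and invariant under permutations. If $I$ is a level of shape $(\Lambda,R)$ and $j\in I_c$, we put
\begin{equation}\label{eq:nu}
\lambda_c(x)^2=\frac1R\sum_{c'\in\Gamma_\Lambda}\br{c-c'}^{-6}\sum_{i\in I_{c'}}\rho_i(x)^2,\qquad
\nu_j(x)^2=\rho_j(x)^2+\lambda_c(x)^2.
\end{equation}
The level to which $\lambda_c$ refers will always be clear. Finally, we set $\nu(x)=(\nu_j(x))_{j=1}^\infty$ and
\[
\norm x=\norm{\nu(x)}_\GG.
\]
Since $\nu_j\le2\sum_{i\in I}\rho_i$ for $j\in I$, Lemma~\ref{lem:G}\ref{G:1} gives
\begin{equation}\label{eq:basic}
\rho_j(x)\le\nu_j(x)\le\norm x\le\sum_i\nu_i(x)\le\sum_i\omega_i\rho_i(x).
\end{equation}
As $\sum_i\omega_i/t_i<\infty$, this norm is dominated by that of $\ell_2$. For the rest of the paper, $\XX$ is the closure of $c_{00}$ in the Banach lattice $\{x\in\ell_4\colon\norm x<\infty\}$. It is a symmetric sequence space, and the above formulas also give the norm of $\XX_d$.

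\begin{lemma}\label{lem:type}
There is a constant $C_0$ such that, if $(\varepsilon_s)$ are independent random signs,
\[
\EE\Big\|\Ind_A\,\nu\Big(\sum_{s=1}^m\varepsilon_sx_s\Big)\Big\|_\GG\le C_0\Big\|\Ind_A\Big(\sum_{s=1}^m\nu(x_s)^2\Big)^{1/2}\Big\|_\GG
\]
for all $A\subseteq\NN$ and $x_1,\dots,x_m\in\XX_d$. Consequently, $\XX$ is superreflexive.
\end{lemma}

\begin{proof}
The norms $\rho_j$ have type $2$ with a uniform constant, because $\ell_2$ and $\ell_4$ have type $2$. So do the norms $\nu_j$, since $\nu_j^2$ is a non-negative combination of the $\rho_i^2$. By Kahane's inequality,
\[
\Big(\EE\,\nu_j\Big(\sum_s\varepsilon_sx_s\Big)^5\Big)^{1/5}\le C\Big(\sum_s\nu_j(x_s)^2\Big)^{1/2},\quad j\in\NN,
\]
and the inequality follows from the $5$-concavity of $\GG$. By Lemma~\ref{lem:G}\ref{G:3}, $\XX$ has type $p_1>1$, so \ref{F:type} applies.
\end{proof}

We next show that, on suitable levels, operators are almost bounded with respect to each of the norms $\nu_j$.

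\begin{proposition}\label{prop:rigid}
Let $\UU\subseteq\BB(\XX_d)$ be finite, let $\tau$ be a shape, and let $\epsilon>0$. There are infinitely many levels $I$ of shape $\tau$ such that
\[
\nu_j(Ux)\le\norm U\nu_j(x)+\epsilon\norm x,\quad U\in\UU,\ j\in I,\ x\in\XX_d.
\]
\end{proposition}

\begin{proof}
By rescaling we can assume that $\norm U=1$ for all $U\in\UU$. Suppose that there is $k_0\ge\abs\UU$ such that the conclusion fails for every level contained in $V_k$, whenever $k\ge k_0$ and $\tau_k=\tau$.

Fix such a $k$, and write $p=p_k$ and $m=m_k$. By the pigeonhole principle there are $U_k\in\UU$, a set $B\subseteq V_k$ with $\abs B\ge4^{k+1}m^4$, and unit vectors $(x_j)_{j\in B}$ such that
\begin{equation}\label{eq:bad}
\nu_j(U_kx_j)>\nu_j(x_j)+\epsilon,\quad j\in B.
\end{equation}
By Lemma~\ref{lem:G}\ref{G:1} and the Cauchy--Schwarz inequality, $\sum_{i\in B}\nu_i(y)\le\abs B^{1/2}\norm y$ for all $y$. Averaging over all subsets of $B$ with $m$ elements, we find one of them, $E_k$, with
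\begin{equation}\label{eq:cross}
\sum_{i,j\in E_k,\ i\ne j}\big(\nu_i(x_j)+\nu_i(U_kx_j)\big)\le2m^2\abs B^{-1/2}\le2^{-k}.
\end{equation}
Let $z_k=m^{-1/p}\sum_{j\in E_k}\varepsilon_jx_j$. We apply Lemma~\ref{lem:type} to $z_k$ and to $U_kz_k$ on each of the sets $\bigcup_{i<k}V_i$, $V_k$ and $\bigcup_{i>k}V_i$. On the first one we use the $\ell_1$-norm, and on the other two we use Lemma~\ref{lem:G}\ref{G:3}. The resulting expectations are at most
\[
C_0(\abs{V_1}+\dots+\abs{V_{k-1}})m^{1/2-1/p},\qquad C_0,\qquad C_0m^{1/p_{k+1}-1/p},
\]
respectively. By \eqref{eq:mk}, we can fix the signs so that
\begin{equation}\label{eq:signs}
\norm{\Ind_{V_k}\nu(z_k)}_\GG+2^k\norm{\Ind_{V_k^c}\nu(z_k)}_\GG+2^k\norm{\Ind_{V_k^c}\nu(U_kz_k)}_\GG\le3C_0.
\end{equation}
Put $a_k=(m^{-1}\sum_{j\in E_k}\nu_j(x_j)^p)^{1/p}\le1$. From \eqref{eq:bad}, \eqref{eq:cross} and $1\le p\le2$ we obtain
\begin{equation}\label{eq:onE}
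\begin{aligned}
\norm{\Ind_{E_k}\nu(z_k)}_p&\le a_k+2^{-k},\\
\norm{\Ind_{E_k}\nu(U_kz_k)}_p&\ge(a_k^p+\epsilon^p)^{1/p}-2^{-k}\ge(a_k^2+\epsilon^2)^{1/2}-2^{-k}.
\end{aligned}
\end{equation}

Start from one admissible index and iterate the map $k\mapsto\kappa(k,E_k)$. This produces an infinite chain, along which some $U\in\UU$ occurs infinitely often as $U_k$. Let $D$ be a set of $r$ indices of the chain at which it occurs, and put
\[
z=\sum_{k\in D}z_k,\qquad a=\Big(\sum_{k\in D}a_k^2\Big)^{1/2}\le\sqrt r.
\]
We have $\nu(z)\le\sum_{k\in D}\nu(z_k)$. Split each $\nu(z_k)$ into its parts on $E_k$, $V_k\setminus E_k$ and $V_k^c$. Parts \ref{G:1} and \ref{G:4} of Lemma~\ref{lem:G}, together with \eqref{eq:signs} and \eqref{eq:onE}, give
\[
\norm z\le(a+1)+3C_0r^{1/4}+3C_0.
\]
On the other hand, $F=\bigcup_{k\in D}E_k$ is special, and on $F$ we have
\[
\nu(Uz)\ge\sum_{k\in D}\Ind_{E_k}\nu(Uz_k)-\sum_{k\in D}\Ind_{V_k^c}\nu(Uz_k).
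\]
Therefore $\norm{Uz}\ge\abs{\nu(Uz)}_F\ge(a^2+r\epsilon^2)^{1/2}-1-3C_0$. Since $\norm{Uz}\le\norm z$,
\[
\sqrt r\,\big((1+\epsilon^2)^{1/2}-1\big)\le(a^2+r\epsilon^2)^{1/2}-a\le3C_0r^{1/4}+6C_0+2.
\]
This is false for large $r$.
\end{proof}

After discarding finitely many coordinates, the term $\lambda_c$ in $\nu_j$ is no longer needed.

\begin{lemma}\label{lem:tail}
Let $S\in\BB(\XX_d)$, $j\in\NN$ and $\epsilon>0$. There is a finite set $F\subseteq\NN$ such that
\[
\rho_j(\Ind_{F^c}Sz)\le6\norm S\rho_j(z)+\epsilon\norm z_2,\quad z\in\ell_2.
\]
\end{lemma}

\begin{proof}
Let $i>j$ be such that $\{i\}$ is a level, so that $\omega_i=2$, and put $k=(t_i/t_j)^8$. Let $w_1,\dots,w_k$ be finitely and disjointly supported, with $\rho_j(w_s)\le b$ and $\norm{w_s}_2\le1$. Adding optimal decompositions gives $\rho_i(\sum_sw_s)\le2k^{3/8}b$. For $l\ne i$,
\[
\rho_l\Big(\sum_sw_s\Big)\le\min\{t_l^{-1}k^{1/2},t_lk^{1/4}\}\le k^{3/8}t_j\theta_{il}.
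\]
Hence, by \eqref{eq:basic},
\begin{equation}\label{eq:up}
\Big\|\sum_sw_s\Big\|\le k^{3/8}(4b+t_j\gamma_i).
\end{equation}
Now let $y_1,\dots,y_k$ be disjointly supported, and write $\sum_sy_s=f+g$. For some $s$, the restrictions of $f$ and $g$ to the support of $y_s$ have norms at most $(2/k)^{1/2}\norm f_2$ and $(2/k)^{1/4}\norm g_4$, respectively. It follows that
\begin{equation}\label{eq:low}
\min_s\rho_j(y_s)\le\sqrt2\,k^{-3/8}\rho_i\Big(\sum_sy_s\Big)\le\sqrt2\,k^{-3/8}\Big\|\sum_sy_s\Big\|.
\end{equation}

Suppose that the lemma fails. Then there are unit vectors $z_n\in\ell_2$ with $\rho_j(\Ind_{(n,\infty)}Sz_n)>6\norm S\rho_j(z_n)+\epsilon$. Passing to a subsequence, we have that $\rho_j(z_n)\to b$, that $z_n\to z$ weakly in $\ell_2$, and that $\norm{z_n-z-w_n}_2\to0$, where $w_n$ are the restrictions of $z_n$ to successive finite intervals. The tails of $Sz$ tend to zero, so
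\[
\liminf_n\rho_j(Sw_n)\ge6\norm Sb+\epsilon,\qquad\limsup_n\rho_j(w_n)\le b.
\]
The sequence $(Sw_n)$ is weakly null, so we can also assume that $\norm{Sw_n-y_n}\to0$ for a disjointly supported sequence $(y_n)$. Apply \eqref{eq:up} and \eqref{eq:low} to $k$ consecutive terms and let their indices go to infinity. We get
\[
6\norm Sb+\epsilon\le\sqrt2\norm S(4b+t_j\gamma_i).
\]
There are arbitrarily large admissible $i$, and $\gamma_i\to0$, so this is a contradiction.
\end{proof}

\section{Grafting matrices onto block averages}\noindent
Let $\sigma=(\sigma_j)_{j=1}^\infty$ be the ordered partition of $\NN$ with $\abs{\sigma_j}=t_j^8$, and put
\[
v_j=t_j^{-3}\Ind_{\sigma_j},\qquad v_j^*(x)=t_j^{-5}\sum_{n\in\sigma_j}x(n)\in\CC^d.
\]
The averaging projection of the DKK method is $P_\sigma x=\sum_jv_jv_j^*(x)$. We have $v_j^*(v_j)=1$, $\norm{v_j}_2=t_j$ and $\norm{v_j}_4=t_j^{-1}$, and H\"older's inequality gives $\abs{v_j^*(x)}\le\rho_j(x)$. Hence $\rho_j(v_j)=1$ and $\rho_j(v_i)\le\theta_{ij}$. Consequently, for any finitely nonzero sequence $(\zeta_i)$ in $\CC^d$,
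\begin{equation}\label{eq:blocks}
\rho_j\Big(\sum_iv_i\zeta_i\Big)\le\abs{\zeta_j}+\frac{\gamma_j}{\omega_j}\sup_i\abs{\zeta_i}.
\end{equation}

We now average a second time, over the scales in each cell. For a level $I$ of shape $(\Lambda,R)$, $x\in\XX_d$ and $\zeta\in(\CC^d)^{\Gamma_\Lambda}$, we set
\[
\alpha_I(x)=\Big(\frac1R\sum_{j\in I_c}v_j^*(x)\Big)_{c\in\Gamma_\Lambda},\qquad
\beta_I(\zeta)=\sum_{c\in\Gamma_\Lambda}\sum_{j\in I_c}v_j\zeta_c.
\]
Then $\alpha_I\beta_I$ is the identity, and $\alpha_I\beta_{I'}=0$ for $I\ne I'$. Moreover, with $\abs\zeta_\infty=\max_c\abs{\zeta_c}$,
\begin{equation}\label{eq:alphabeta}
\abs{\alpha_I(x)_c}\le\Big(\frac1R\sum_{j\in I_c}\rho_j(x)^2\Big)^{1/2},\qquad\rho_j(\beta_I\zeta)\le2\abs\zeta_\infty.
\end{equation}

Let $a=(a_\Lambda)_{\Lambda=1}^\infty$, where $a_\Lambda$ is a matrix indexed by $\Gamma_\Lambda\times\Gamma_\Lambda$ whose entries are $d\times d$ matrices. Let $\norm a_*$ be the supremum, over all $\Lambda$, of the row sums and column sums of the numbers $\br{c-c'}^3\norm{a_\Lambda(c,c')}$. The families with $\norm a_*<\infty$ form an algebra, whose unit we denote by $1$. We omit the index $\Lambda$ when it is determined by the context, and we define the \emph{graft} of $a$ by
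\[
\DD(a)=\sum_I\beta_I\,a\,\alpha_I.
\]
It vanishes on the kernel of $P_\sigma$ and takes its values in the range of $P_\sigma$.

\begin{lemma}\label{lem:graft}
The map $\DD$ is an algebra homomorphism into $\BB(\XX_d)$, with $\norm{\DD(a)}\le3\norm a_*$ and $\alpha_I\DD(a)=a\alpha_I$. For $j\in I_c$ and $x\in\XX_d$,
\begin{align}
\abs{(a\alpha_Ix)_c}&\le\norm a_*\lambda_c(x),\label{eq:g1}\\
\rho_j(\DD(a)x)&\le\abs{(a\alpha_Ix)_c}+\gamma_j\norm a_*\norm x,\label{eq:g2}\\
\rho_j(\DD(a)x-\beta_Ia\alpha_Ix)&\le\gamma_j\norm a_*\norm x.\label{eq:g3}
\end{align}
\end{lemma}

\begin{proof}
By density, we can assume that $x$ is finitely supported. Put $\abs\zeta_{(c)}^2=\sum_{c'}\br{c-c'}^{-6}\abs{\zeta_{c'}}^2$. Since $\br{c-c''}\le\br{c-c'}\br{c'-c''}$, Schur's test gives $\abs{a\zeta}_{(c)}\le\norm a_*\abs\zeta_{(c)}$. So, by \eqref{eq:alphabeta},
\[
\abs{(a\alpha_Ix)_c}\le\abs{a\alpha_Ix}_{(c)}\le\norm a_*\lambda_c(x)\le\norm a_*\norm x.
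\]
This proves \eqref{eq:g1}, and then \eqref{eq:g2} and \eqref{eq:g3} follow from \eqref{eq:blocks}. More precisely, \eqref{eq:blocks} bounds $(\rho_j(\DD(a)x))_j$ by the sum of two sequences, which we insert in \eqref{eq:nu}. The first one contributes at most $\sqrt2\norm a_*\nu_j(x)$ to $\nu_j(\DD(a)x)$. The second one contributes a sequence whose $\ell_1$-norm is at most $\sum_j\gamma_j\norm a_*\norm x$, as in \eqref{eq:basic}. This gives the norm estimate. The algebraic identities are immediate.
\end{proof}

\section{Existence of approximate solutions}\label{sect:BU}\noindent
By \eqref{eq:g1}, a graft hardly acts on a vector that lives at a single scale when $R$ is large. Our aim is to separate this kind of action from the rest of an arbitrary operator. We begin by cutting vectors into scales.

For $x\in\XX_d$, let $h_j$ be the $t_j^8$-th term of the non-increasing rearrangement of $\abs x$. Put
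\[
\LL_jx=x\min\{1,h_j/\abs x\},\qquad\HH_jx=x-\LL_jx,
\]
with the value $0$ where $x$ vanishes. These maps are odd and positively homogeneous. They are continuous on $\XX_d$, because $\HH_j$ is Lipschitz for the supremum norm and $\HH_jx$ has fewer than $t_j^8$ nonzero coordinates. If $l<l'$, the vector $\HH_{l'}x-\HH_lx=\LL_lx-\LL_{l'}x$ is pointwise dominated by both $\abs{\HH_{l'}x}$ and $\abs{\LL_lx}$, and $\abs{\HH_lx+\LL_{l'}x}\le\abs x$.

\begin{lemma}\label{lem:cut}
We have $\norm{\HH_jx}_2\le t_j\rho_j(x)$ and $\norm{\LL_jx}_4\le2t_j^{-1}\rho_j(x)$. Hence,
\[
\rho_i(\HH_jx)\le\theta_{ij}\rho_j(x)\ \text{ if } i>j,\qquad\rho_i(\LL_jx)\le2\theta_{ij}\rho_j(x)\ \text{ if } i<j.
\]
\end{lemma}

\begin{proof}
Let $t=t_j$, $x=f+g$ and $r=t^{-1}\norm f_2+t\norm g_4$. If $A$ is the set of the $t^8$ largest coordinates of $\abs x$, then $\norm{\Ind_Ax}_2\le\norm f_2+t^2\norm g_4=tr$. This proves the first inequality and shows that $h_j\le t^{-3}r$. Since $\abs{\LL_jx}\le\min\{\abs f,h_j\}+\abs g$,
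\[
\norm{\LL_jx}_4\le(h_j\norm f_2)^{1/2}+\norm g_4\le2r/t.\qedhere
\]
\end{proof}

For the rest of this section we fix $M\ge1$, a shape $(\Lambda,R)$ with $R\ge6$, and a finite set $\UU\subseteq\BB(\XX_d)$. By Proposition~\ref{prop:rigid}, we can let $I=[j_0,j_1]$ run through a sequence of levels of this shape, with $j_0\to\infty$, along which
\begin{equation}\label{eq:rigid}
\nu_j(Ux)\le\norm U\nu_j(x)+o(1)\norm x,\quad U\in\UU,\ j\in I.
\end{equation}
Here and below, $o(1)$ tends to zero along this sequence and does not depend on the vectors involved. In particular, $\max_{j\in I}\gamma_j=o(1)$. The letter $C$ denotes constants that depend only on $M$, and $C'$ denotes constants that may also depend on the shape. Neither depends on $I$. Put
\[
\mu(x)=\max_{j\in I}\rho_j(x).
\]
By \eqref{eq:sum}, $\nu_j(x)\le C\mu(x)$ for $j\in I$.

Let $\HH_l'$ be $0$ if $l<j_0$, $\HH_l$ if $l\in I$, and $\Id$ if $l>j_1$. The \emph{part of $y$ near the scale $j\in I$} is
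\[
Z_jy=\HH'_{j+2}y-\HH'_{j-2}y.
\]
We have $\abs{Z_jy}\le\abs y$. By Lemma~\ref{lem:cut}, for all $c$ and all $i\in I$ with $\abs{i-j}>2$,
\begin{equation}\label{eq:near}
\begin{aligned}
\rho_j(y-Z_jy)+\rho_i(Z_jy)&\le o(1)\norm y,\\
\lambda_c(Z_jy)&\le3R^{-1/2}\mu(y)+o(1)\norm y.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:flat}
Let $S\in\UU$ with $\norm S\le M$. For each $I$ there is a continuous, odd, positively homogeneous map $K_S\colon\XX_d\to\XX_d$, whose values are all supported in one finite set, such that $\norm{K_Sy}\le C'\mu(y)$ and
\[
\rho_j(Sy-K_Sy-SZ_jy)\le CR^{-1/2}\mu(y)+o(1)\norm y,\quad j\in I,\ y\in\XX_d.
\]
\end{lemma}

\begin{proof}
For $j_0-1\le l\le j_1$ put $y_l=\HH'_{l+1}y-\HH'_ly$. Then $y=\sum_ly_l$, $\abs{y_l}\le\abs y$, and $Z_jy$ is the sum of the $y_l$ with $j-2\le l\le j+1$. Call $l$ \emph{interior} if $j_0+1\le l\le j_1-2$. At most four indices are not interior. Using Lemma~\ref{lem:tail} with $\epsilon=t_{j_1}^{-2}$, choose a finite set $F$ that works for all $j\in I$. Define
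\[
k_l=(\HH_{l-1}+\LL_{l+2})(\Ind_FSy_l)\ \text{ for $l$ interior},
\]
$k_l=0$ otherwise, and $K_Sy=\sum_lk_l$. This map is continuous, odd and positively homogeneous, and its values are supported in $F$.

If $l$ is interior, Lemma~\ref{lem:cut} and \eqref{eq:basic} give
\[
\norm{y_l}_2\le t_{j_1}\mu(y),\qquad\norm{y_l}\le(4\abs I+3)\mu(y).
\]
Since $\abs{k_l}\le\abs{Sy_l}$, we obtain $\norm{K_Sy}\le C'\mu(y)$.

For the main estimate we assume that $\norm y=1$ and put $\Delta=R^{-1/2}\mu(y)$. For every $l$ and every $j\in I\setminus\{l,l+1\}$, Lemma~\ref{lem:cut} gives $\rho_j(y_l)\le o(1)$. Hence $\nu_j(y_l)\le2\Delta+o(1)$ for these $j$, and by \eqref{eq:rigid},
\begin{equation}\label{eq:P1}
\rho_j(Sy_l)\le C\Delta+o(1),\quad j\in I\setminus\{l,l+1\}.
\end{equation}
Next,
\begin{equation}\label{eq:P2}
\rho_j(k_l)\le C\Delta+o(1),\quad j\in I.
\end{equation}
Indeed, this follows from \eqref{eq:P1} if $j\notin\{l,l+1\}$, and from Lemma~\ref{lem:cut} otherwise. Finally, if $l$ is interior, then
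\[
Sy_l-k_l=\Ind_{F^c}Sy_l+(\HH_{l+2}-\HH_{l-1})(\Ind_FSy_l).
\]
The choice of $F$ controls the first summand and Lemma~\ref{lem:cut} controls the second one, so that
\begin{equation}\label{eq:P3}
\rho_j(Sy_l-k_l)\le o(1),\quad j\in I\setminus[l-1,l+2].
\end{equation}
Now, with $L=[j-2,j+1]$,
\[
Sy-K_Sy-SZ_jy=\sum_{l\notin L}(Sy_l-k_l)-\sum_{l\in L}k_l.
\]
The number of terms is fixed. The interior terms of the first sum are covered by \eqref{eq:P3}. At most eight terms remain, and they are covered by \eqref{eq:P1} and \eqref{eq:P2}.
\end{proof}

We come to the main tool. It says that the system of conditions ``$T_cx=\beta_I\xi$ at the scales in $I_c$'' behaves as a square linear system in $x$ would, provided that the operators $T_c$ vary slowly and are invertible modulo grafts.

\begin{proposition}\label{prop:BU}
Let $M\ge1$ and $\eta>0$, let $(\Lambda,R)$ be a shape with $R\ge6$, and put $\delta=\eta+R^{-1/2}$. For each $c\in\Gamma_\Lambda$, let $S_c,T_c\in\BB(\XX_d)$ satisfy
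\[
S_cT_c=\Id-\DD(a^c),\qquad T_cS_c=\Id-\DD(b^c),
\]
where $\norm{S_c}$, $\norm{T_c}$, $\norm{a^c}_*$ and $\norm{b^c}_*$ are at most $M$. Suppose that $\norm{S_c-S_{c'}}\le\eta$ and $\norm{T_c-T_{c'}}\le\eta$ whenever $c$ and $c'$ label consecutive cells. Put
\[
\Delta_c=\Big(\sum_{c'}\br{c-c'}^{-6}\norm{T_c-T_{c'}}^2\Big)^{1/2}.
\]
Let $W$ be a subspace of $(\CC^d)^{\Gamma_\Lambda}$, and let $\Psi$ be a linear map on $(\CC^d)^{\Gamma_\Lambda}$ with $\rank\Psi<\dim W$. Then there are a level $I$ of shape $(\Lambda,R)$, $x\in\XX_d$ and $\xi\in W$ such that
\[
\Psi\alpha_Ix=0,\qquad\max\{\mu(x),\abs\xi_\infty\}=1,
\]
and, for all $c$ and all $j\in I_c$,
\begin{enumerate}[label=(\roman*),leftmargin=*,widest=iii]
\item\label{BU:1} $\gamma_j\norm x\le\delta$,
\item\label{BU:2} $\rho_j(T_cx-\beta_I\xi)\le C\delta$,
\item\label{BU:3} $\nu_j(T_cx-\beta_I\xi)\le C(\delta+\Delta_c)$, and
\item\label{BU:4} $\rho_j(x)\le C(\delta+\Delta_c+\abs\xi_\infty)+\abs{(a^c\alpha_Ix)_c}$.
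\end{enumerate}
The constant $C$ depends only on $M$.
\end{proposition}

\begin{proof}
Let $\UU$ consist of the operators $S_c$ and $T_c$ and of the differences $S_c-S_{c'}$ and $T_c-T_{c'}$. We write $\alpha=\alpha_I$ and $\beta=\beta_I$. For $x\in\XX_d$ and $\xi\in W$ put
\[
\mm=\max\{\mu(x),\abs\xi_\infty\},\qquad\nn=\norm x+\abs\xi_\infty,\qquad y_c=T_cx-\beta\xi.
\]
We abbreviate $o(1)\nn$ to $o(\nn)$. We have $\norm{\beta\zeta}\le C'\abs\zeta_\infty$, $\norm{y_c}\le C'\nn$ and $\mu(y_c)\le C\mm+o(\nn)$.

Choose a finite set $F$ which contains $\bigcup_{j\in I}\sigma_j$ and the supports of the values of all the maps $K_{S_c}$, and which is so large that $\norm{\Ind_{F^c}S_c\beta\xi}\le o(1)\abs\xi_\infty$ for all $c$ and $\xi$. Define
\[
K_c=K_c(x,\xi)=\beta a^c\alpha x+\Ind_FS_c\beta\xi+K_{S_c}y_c.
\]
This vector is supported in $F$, and
\begin{equation}\label{eq:Knorm}
\norm{K_c}\le C'\mm+o(\nn).
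\end{equation}
Since $x=S_cy_c+S_c\beta\xi+\DD(a^c)x$, it follows from \eqref{eq:g3} and Lemma~\ref{lem:flat} that
\begin{equation}\label{eq:Kc}
\rho_j(x-K_c-S_cZ_jy_c)\le CR^{-1/2}\mm+o(\nn),\quad j\in I,\ c\in\Gamma_\Lambda.
\end{equation}

Let $c$ and $c'$ label consecutive cells, let $j\in I$, and put $z=Z_jy_c$ and $z'=Z_jy_{c'}$. By \eqref{eq:near} and \eqref{eq:rigid}, $\nu_j(z)\le C\mm+o(\nn)$ and
\[
\nu_j(z-z')\le\rho_j((T_c-T_{c'})x)+CR^{-1/2}\mm+o(\nn)\le C\delta\mm+o(\nn).
\]
Apply \eqref{eq:rigid} to both summands of $S_cz-S_{c'}z'=(S_c-S_{c'})z+S_{c'}(z-z')$. Together with \eqref{eq:Kc}, this gives
\begin{equation}\label{eq:diff}
\rho_j(K_c-K_{c'})\le C\delta\mm+o(\nn),\quad j\in I.
\end{equation}

We now glue the maps $K_c$. Let $c_1,\dots,c_{\Lambda^2}$ be the labels of the cells in their natural order, let $n_i=\min I_{c_{i+1}}$ and $D_i=K_{c_{i+1}}-K_{c_i}$, and set
\[
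K=K_{c_1}+\sum_{i=1}^{\Lambda^2-1}\LL_{n_i}D_i.
\]
For every $k$ we have
\[
K-K_{c_k}=-\sum_{i<k}\HH_{n_i}D_i+\sum_{i\ge k}\LL_{n_i}D_i.
\]
Let $j\in I_{c_k}$. By Lemma~\ref{lem:cut} and \eqref{eq:Knorm}, the value of $\rho_j$ at each summand is $o(\nn)$, unless $i=k-1$ and $j=n_{k-1}$. In that case it is at most $\rho_j(D_{k-1})$, to which \eqref{eq:diff} applies. Combining this with \eqref{eq:Kc}, we obtain
\begin{equation}\label{eq:glued}
\rho_j(x-K-S_cZ_jy_c)\le C\delta\mm+o(\nn),\quad j\in I_c.
\end{equation}

The map $(x,\xi)\mapsto(x-K(x,\xi),\Psi\alpha x)$ is continuous and odd from $(\CC^d)^F\times W$ into $(\CC^d)^F\times\operatorname{ran}\Psi$. By \ref{F:BU}, it vanishes at some $(x,\xi)\ne0$. Since $x=K(x,\xi)$, \eqref{eq:Knorm} gives $\nn\le C'\mm+o(\nn)$. So, if $I$ is far enough along the sequence, $\nn\le C'\mm$. By homogeneity we can assume that $\mm=1$. From now on all the error terms are $o(1)$, and we take $I$ so far along that each of them is at most $\delta$. In particular, \ref{BU:1} holds.

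Let $j\in I_c$ and $z=Z_jy_c$. By \eqref{eq:glued}, $\rho_j(S_cz)\le C\delta$. As $R\ge6$, there is $i\in I_c$ with $\abs{i-j}>2$. Then \eqref{eq:rigid} and \eqref{eq:near} yield
\[
\lambda_c(S_cz)\le\nu_i(S_cz)\le M\nu_i(z)+\delta\le C\delta.
\]
Thus $\nu_j(S_cz)\le C\delta$. Since $z=T_cS_cz+\DD(b^c)z$, we deduce from \eqref{eq:rigid}, \eqref{eq:g1}, \eqref{eq:g2} and \eqref{eq:near} that
\[
\rho_j(z)\le M\nu_j(S_cz)+M\lambda_c(z)+2\delta\le C\delta.
\]
One more application of \eqref{eq:near} proves \ref{BU:2}.

If $i\in I_{c'}$, then \ref{BU:2} and \eqref{eq:rigid} give
\[
\rho_i(y_c)\le\rho_i(y_{c'})+\rho_i((T_c-T_{c'})x)\le C\delta+C\norm{T_c-T_{c'}}.
\]
Inserting this in \eqref{eq:nu} and using \eqref{eq:sum} proves \ref{BU:3}. Finally, by \ref{BU:3} and \eqref{eq:alphabeta}, $\nu_j(T_cx)\le C(\delta+\Delta_c+\abs\xi_\infty)$. Hence \ref{BU:4} follows from $x=S_cT_cx+\DD(a^c)x$, \eqref{eq:rigid} and \eqref{eq:g2}.
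\end{proof}

\section{Symmetric spaces with many complex structures}\label{sect:complex}\noindent
Let $\TT^2=(\RR/2\pi\ZZ)^2$, and consider the Pauli matrices
\[
\pau_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\pau_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\quad
\pau_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
A smooth map $h$ from $\TT^2$ into the unit sphere $S^2\subseteq\RR^3$ defines a field of orthogonal projections of rank one,
\[
e_h=\tfrac12(1+h\cdot\pau),\qquad h\cdot\pau=h_1\pau_1+h_2\pau_2+h_3\pau_3.
\]
Recall that $\int_{\TT^2}h\cdot(\partial_1h\times\partial_2h)=4\pi\deg h$.

A smooth matrix-valued function $f(\varphi)=\sum_{n\in\ZZ^2}\hat f(n)e^{in\cdot\varphi}$ acts on vector-valued functions on $\Gamma_\Lambda$ in two ways:
\[
(\sM(f)\zeta)_c=f(2\pi c/\Lambda)\,\zeta_c,\qquad(\sC(f)\zeta)_c=\sum_{n\in\ZZ^2}\hat f(n)\,\zeta_{c-n}.
\]
Both maps $\sM$ and $\sC$ preserve products and adjoints, and
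\[
\norm{\sC(f)}_*\le\sum_n(1+\abs{n_1}+\abs{n_2})^3\norm{\hat f(n)}<\infty.
\]
When the values of $\zeta$ lie in a tensor product, $\sM$ acts on the first factor and $\sC$ on the second one. The following lemma is a form of the index formula for almost commuting matrices (cf.\ \cite{EL,Kitaev}). We include a proof.

\begin{lemma}\label{lem:rank}
Let $g,h\colon\TT^2\to S^2$ be smooth. For all large $\Lambda$ there is an idempotent $\Psi$ on $(\CC^2\otimes\CC^2)^{\Gamma_\Lambda}$ with
\[
\rank\Psi=\Lambda^2-\deg g\,\deg h
\]
and $\abs{(\Psi-\sM(e_g)\sC(e_h))\zeta}_\infty\le C\Lambda^{-1}\abs\zeta_\infty$ for all $\zeta$. Here $C$ depends only on $g$ and $h$.
\end{lemma}

\begin{proof}
Put $\sE=\sM(e_g)$, $\sP=\sC(e_h)$ and $\sB=\sP\sE-\sE\sP$. Taylor's formula gives
\begin{equation}\label{eq:comm}
\sB=\frac{2\pi i}\Lambda\sum_{k=1}^2\sM(\partial_ke_g)\,\sC(\partial_ke_h)+O(\Lambda^{-2}),
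\end{equation}
in the operator norms of both $\ell_2$ and $\ell_\infty$. In the same way, $\sM(f)$ and $\sC(f')$ commute up to $O(\Lambda^{-1})$ for any smooth $f$ and $f'$.

The operator $a=\sE\sP$ satisfies $a^2-a=\sE\sB\sP=O(\Lambda^{-1})$. So, for large $\Lambda$,
\[
\Psi=\tfrac12+(a-\tfrac12)\big(1+4(a^2-a)\big)^{-1/2}
\]
is an idempotent with $\Psi-a=O(\Lambda^{-1})$. It is the spectral projection of $a$ for the eigenvalues near $1$. The nonzero eigenvalues of $a$ are those of $\sA=\sE\sP\sE$, with the same multiplicities. Hence $\rank\Psi$ is the number of eigenvalues of $\sA$ larger than $1/2$.

We have $0\le\sA\le1$ and $\sA-\sA^2=-\sE\sB^2$, and $\sB^2$ commutes with $\sE$. For $t\in[0,1]$,
\[
\Ind_{(1/2,1]}(t)=t+(2t-1)(t-t^2)+O\big((t-t^2)^2\big).
\]
Since the dimension is $4\Lambda^2$, it follows that
\[
\rank\Psi=\tr\sA-\tr\big(\sE(2\sP-1)\sB^2\big)+O(\Lambda^{-2}).
\]
As $\tr e_g=\tr e_h=1$ at every point, $\tr\sA=\Lambda^2$. Let $[f]$ denote the mean value of $\tr f$ on $\TT^2$. Comparing Riemann sums with integrals gives $\tr(\sM(f)\sC(f'))=\Lambda^2[f][f']+O(\Lambda)$. So, by \eqref{eq:comm},
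\[
\rank\Psi=\Lambda^2+4\pi^2\sum_{k,l=1}^2[e_g\,\partial_ke_g\,\partial_le_g]\,[(2e_h-1)\,\partial_ke_h\,\partial_le_h]+O(\Lambda^{-1}).
\]
Now $\tr((2e_h-1)\partial_ke_h\partial_le_h)=\frac i2\,h\cdot(\partial_kh\times\partial_lh)$. Hence the second factor is antisymmetric in $(k,l)$, and equals $i\deg h/(2\pi)$ for $(k,l)=(1,2)$. Writing $e_g=\frac12+\frac12(2e_g-1)$, we see that the antisymmetric part of the first factor equals $i\deg g/(4\pi)$ for $(k,l)=(1,2)$. Thus $\rank\Psi=\Lambda^2-\deg g\deg h+O(\Lambda^{-1})$, and the rank is an integer.
\end{proof}

We fix the map $g=G/\abs G$, where
\[
G(\varphi)=(\sin\varphi_1,\ 1-\cos\varphi_1-\cos\varphi_2,\ \sin\varphi_2).
\]
The function $G$ has no zeros. The point $(0,-1,0)$ is a regular value of $g$ whose only preimage is $0$, so $\deg g=\pm1$.

An \emph{admissible sequence} will be a sequence $\mathbf h=(h^\Lambda)_{\Lambda=1}^\infty$ of smooth maps from $\TT^2$ into $S^2$ with only finitely many different terms. We let $e(\mathbf h)$ be the family whose $\Lambda$th matrix is $\sC(e_{h^\Lambda})$. For $d>2$ we extend its entries by zeros to $d\times d$ matrices.

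\begin{proposition}\label{prop:K0}
Let $\mathbf h$ and $\mathbf k$ be admissible sequences such that $\deg h^\Lambda\ne\deg k^\Lambda$ for infinitely many $\Lambda$. Then, for every $d\ge2$, the idempotents $\Id-\DD(e(\mathbf h))$ and $\Id-\DD(e(\mathbf k))$ are not equivalent in $\BB(\XX_d)$.
\end{proposition}

\begin{proof}
Put $a=e(\mathbf h)$ and $b=e(\mathbf k)$. Suppose that $ST=\Id-\DD(a)$ and $TS=\Id-\DD(b)$. We can assume that $\DD(b)T=0$ and $\DD(a)S=0$. In this proof $C$ does not depend on $\Lambda$ or $R$.

Take a large $\Lambda$ with $\deg h^\Lambda\ne\deg k^\Lambda$. Lemma~\ref{lem:rank} gives idempotents $\Psi$ and $\Psi'$ on $(\CC^2\otimes\CC^d)^{\Gamma_\Lambda}$, of different ranks, which are within $C/\Lambda$ of $\sM(e_g)a$ and $\sM(e_g)b$, respectively. Interchanging $(S,a)$ and $(T,b)$ if necessary, we can assume that $\rank\Psi<\rank\Psi'$.

Put $e_c=e_g(2\pi c/\Lambda)$, and consider on $\XX_{2d}=\CC^2\otimes\XX_d$ the operators
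\[
T_c=e_c\otimes T+(1-e_c)\otimes\Id,\qquad S_c=e_c\otimes S+(1-e_c)\otimes\Id.
\]
They satisfy the hypotheses of Proposition~\ref{prop:BU} with $a^c=e_c\otimes a$, $b^c=e_c\otimes b$, $\eta=C/\Lambda$, and a bound $M$ independent of $\Lambda$. Moreover, $\norm{T_c-T_{c'}}\le C\abs{c-c'}/\Lambda$, so $\Delta_c\le C/\Lambda$ by \eqref{eq:sum}. We apply the proposition with $W=\operatorname{ran}\Psi'$ and $R=\Lambda^2$, so that $\delta\le C/\Lambda$. Let $I$, $x$ and $\xi$ be as in its conclusion.

Since $\DD(b^c)T_c=0$, we have $b^c\alpha_I(T_cx-\beta_I\xi)=-b^c\xi$. By \eqref{eq:g1} and \ref{BU:3},
\[
\abs{(\sM(e_g)b\xi)_c}=\abs{(b^c\xi)_c}\le C/\Lambda,\quad c\in\Gamma_\Lambda.
\]
As $\xi=\Psi'\xi$, it follows that $\abs\xi_\infty\le C/\Lambda$. Likewise, $\Psi\alpha_Ix=0$ and $\abs{\alpha_Ix}_\infty\le1$ give
\[
\abs{(a^c\alpha_Ix)_c}=\abs{(\sM(e_g)a\alpha_Ix)_c}\le C/\Lambda.
\]
By \ref{BU:4}, $\mu(x)\le C/\Lambda$. For large $\Lambda$ this contradicts $\max\{\mu(x),\abs\xi_\infty\}=1$.
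\end{proof}

\begin{theorem}\label{thm:complex}
The superreflexive space $\XX^\RR$, which has a $1$-symmetric basis, admits a continuum of pairwise non-isomorphic complex structures, none of which is isomorphic to its conjugate.
\end{theorem}

\begin{proof}
We work on $\XX_2^\RR\simeq\XX^\RR$, whose complexification is $\XX_2$. Call a smooth map $h\colon\TT^2\to S^2$ \emph{real} if $h_1$ and $h_3$ are odd and $h_2$ is even. Then $f=ih\cdot\pau$ satisfies $f^2=-1$ and $\overline{f(-\varphi)}=f(\varphi)$, so its Fourier coefficients are real matrices. The map $g$ and the constant map $(0,1,0)$ are real.

The real matrix $J_0=i\pau_2$ acts coordinatewise on $\XX_2$ and commutes with the projection $Q=\Id-\DD(1)$. For an admissible sequence $\mathbf h$ of real maps, put
\[
J_{\mathbf h}=QJ_0+\DD\big(i(2e(\mathbf h)-1)\big).
\]
This operator preserves $\XX_2^\RR$, and $J_{\mathbf h}^2=-\Id$.

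Suppose that $AJ_{\mathbf h}=J_{\mathbf k}A$ for an invertible operator $A$ on $\XX_2^\RR$, which we extend to $\XX_2$. Consider the idempotents
\[
\Pi_{\mathbf h}=\tfrac12(\Id+iJ_{\mathbf h})=\tfrac12Q(1-\pau_2)+\DD(1-e(\mathbf h)),\qquad\Theta=\tfrac12Q(1+\pau_2).
\]
We have $\Theta\Pi_{\mathbf h}=\Pi_{\mathbf h}\Theta=0$ and $\Pi_{\mathbf h}+\Theta=\Id-\DD(e(\mathbf h))$, the same relations hold for $\mathbf k$, and $A\Pi_{\mathbf h}=\Pi_{\mathbf k}A$. Hence $T=A\Pi_{\mathbf h}+\Theta$ and $S=A^{-1}\Pi_{\mathbf k}+\Theta$ satisfy
\[
ST=\Id-\DD(e(\mathbf h)),\qquad TS=\Id-\DD(e(\mathbf k)).
\]
By Proposition~\ref{prop:K0}, $\deg h^\Lambda=\deg k^\Lambda$ for all but finitely many $\Lambda$.

Next, $\pau_3(-J_{\mathbf h})\pau_3=J_{\mathbf h'}$, where $\mathbf h'$ is obtained by changing the sign of the third component of each $h^\Lambda$. This reverses the sign of the degrees. So $J_{\mathbf h}$ is not isomorphic to its conjugate if $\deg h^\Lambda\ne0$ for infinitely many $\Lambda$.

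To finish, given $N\subseteq\NN$, let $h^\Lambda=g$ for $\Lambda\in N$ and $h^\Lambda=(0,1,0)$ otherwise. Then let $N$ run through a continuum of infinite sets with pairwise finite intersections.
\end{proof}

A complex space with an unconditional basis is isomorphic to its conjugate, by conjugation of the coefficients. We thus obtain the following.

\begin{corollary}
There is a superreflexive complex Banach space which has no unconditional basis, although its underlying real space has a symmetric basis.
\end{corollary}

\section{Symmetric spaces with a disconnected linear group}\noindent
The complex structures of Section~\ref{sect:complex} use both directions of the torus. One direction suffices to disconnect the linear group. Let $u=(1,0)\in\Gamma_\Lambda$. Given a sequence $k=(k_\Lambda)_{\Lambda=1}^\infty$ in $\{-1,0,1\}$, let $s$ be the family of permutation matrices defined on $\zeta=(\zeta^1,\dots,\zeta^d)\in(\CC^d)^{\Gamma_\Lambda}$ by
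\[
(s\zeta)_c=(\zeta^1_{c-k_\Lambda u},\zeta^2_c,\dots,\zeta^d_c),
\]
and put $U_k=\Id+\DD(s-1)$. By Lemma~\ref{lem:graft}, $U_k$ is invertible, with inverse $U_{-k}$. It preserves real vectors, and on $\XX_d$ it is the direct sum of the corresponding operator on $\XX$ and the identity.

\begin{proposition}\label{prop:K1}
If $k_\Lambda\ne0$ for infinitely many $\Lambda$, then, for every $d\in\NN$, the operator $U_k$ does not belong to the component of the identity in $\GL(\XX_d)$.
\end{proposition}

\begin{proof}
Passing to the inverse if necessary, we can assume that $k_\Lambda=1$ for infinitely many $\Lambda$. Suppose that the conclusion fails for $U=U_k$. Since $\GL(\XX_d)$ is open in $\BB(\XX_d)$, there is a piecewise linear path $(A_t)_{0\le t\le1}$ of invertible operators with $A_t=U$ for $t\le1/3$ and $A_t=\Id$ for $t\ge2/3$. Both $A_t$ and $A_t^{-1}$ are Lipschitz in $t$. Below, $C$ depends only on this path.

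Take a large $\Lambda$ with $k_\Lambda=1$. For $c=(c_1,c_2)\in\{1,\dots,\Lambda\}^2$ put $T_c=A_{c_1/\Lambda}$ and $S_c=T_c^{-1}$. The first coordinates of the labels of consecutive cells differ by at most $1$ as integers. So Proposition~\ref{prop:BU} applies with $a^c=b^c=0$, $\eta=C/\Lambda$ and $R=\Lambda^2$. We take $\Psi=0$, and we let $W$ be the line of those $\xi$ whose only possibly nonzero entry is $\xi^1_{(1,1)}$. Let $I$, $x$ and $\xi$ be as in the conclusion, and put $\zeta=\alpha_Ix$.

By \ref{BU:2} and \eqref{eq:alphabeta},
\begin{equation}\label{eq:ends}
\begin{aligned}
\abs{(s\zeta)_c-\xi_c}&\le C/\Lambda\quad\text{if }c_1\le\Lambda/3,\\
\abs{\zeta_c}&\le C/\Lambda\quad\text{if }c_1\ge2\Lambda/3.
\end{aligned}
\end{equation}
The first entry of $(s\zeta)_{(1,1)}$ is $\zeta^1_{(\Lambda,1)}$. Hence \eqref{eq:ends} gives $\abs\xi_\infty\le C/\Lambda$. Consequently, $\rho_j(T_cx)\le C/\Lambda$ for all $c$ and all $j\in I_c$. We now estimate $\rho_j(x)$ for $j\in I_c$ in three cases.

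If $c_1>3\Lambda/4$, then $T_c=\Id$, so $\rho_j(x)\le C/\Lambda$.

If $c_1<\Lambda/4$ and $\Lambda\ge12$, the first line of \eqref{eq:ends} applies to both $c$ and $c+u$. Therefore
\[
\abs{(s\zeta)_c}\le C/\Lambda,\qquad\abs{\zeta_c}\le\abs{(s\zeta)_c}+\abs{(s\zeta)_{c+u}}\le C/\Lambda.
\]
Since $x=T_cx-\DD(s-1)x$, \eqref{eq:g2} and \ref{BU:1} give $\rho_j(x)\le C/\Lambda$.

If $\Lambda/4\le c_1\le3\Lambda/4$, then for every $c'$ the distance between the integers $c_1$ and $c_1'$ is at most $3\abs{c-c'}$. Hence $\Delta_c\le C/\Lambda$, and \ref{BU:4} gives $\rho_j(x)\le C/\Lambda$.

Thus $\max\{\mu(x),\abs\xi_\infty\}\le C/\Lambda$, which is a contradiction for large $\Lambda$.
\end{proof}

\begin{theorem}\label{thm:GL}
The linear groups of the superreflexive symmetric sequence spaces $\XX$ and $\XX^\RR$ have a continuum of connected components.
\end{theorem}

\begin{proof}
For $N,N'\subseteq\NN$ we have $U_{\Ind_N}U_{\Ind_{N'}}^{-1}=U_{\Ind_N-\Ind_{N'}}$. By Proposition~\ref{prop:K1}, $U_{\Ind_N}$ and $U_{\Ind_{N'}}$ lie in different components of $\GL(\XX)$ whenever the symmetric difference of $N$ and $N'$ is infinite. These operators are real, and a path in $\GL(\XX^\RR)$ extends to a path in $\GL(\XX)$. So they also lie in different components of $\GL(\XX^\RR)$. There cannot be more components, because the spaces are separable.
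\end{proof}

We close by combining the two obstructions.

\begin{corollary}\label{cor:homotopy}
The groups $K_0(\BB(\XX))$ and $K_1(\BB(\XX))$ are nonzero, and $\pi_n(\GL(\XX))\ne0$ for every $n\ge0$.
\end{corollary}

\begin{proof}
The algebra of $d\times d$ matrices over $\BB(\XX)$ is $\BB(\XX_d)$. Propositions~\ref{prop:K0} and \ref{prop:K1} hold for all large $d$, so they provide two different classes in $K_0(\BB(\XX))$ and a nonzero class in $K_1(\BB(\XX))$. By \ref{F:Bott}, for each $n$ there is $d$ with $\pi_n(\GL(\XX_d))\ne0$. Since $\XX_d\simeq\XX$, the groups $\GL(\XX_d)$ and $\GL(\XX)$ are homeomorphic.
\end{proof}

\end{document}
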